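\documentclass{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\Gal}{\mathrm{Gal}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\rk}{rk}

\makeatletter
\let\c@equation\c@thm
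\makeatother
\numberwithin{equation}{section}

\title{A non-orthogonality result for mod $p$ Hecke eigenspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $\GL_2(\Q_p)$ there are no higher extensions between mod $p$ representations with different Galois parameters. We show that this fails for every other $\GL_n(F)$ with $n\geq 2$ and $p\nmid 2n$, including $\GL_3(\Q_p)$. Given \emph{any} two irreducible mod $p$ representations of $\Gal_F$ with the same determinant, the Hecke eigenspace attached to the first has a nonzero $\Ext^n$ into completed cohomology localized at the second. We also prove a purely local version for all split simple groups when the residue degree of $F$ is large. It applies to any two admissible representations of maximal dimension, and hence to all pairs of Hecke eigensystems. By a duality involving Kohlhaase's top smooth dual, both results amount to finding the Steinberg representation inside a tensor product.
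\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A complex irreducible representation $\pi$ of a $p$-adic reductive group $G$ has an invariant pairing with only one irreducible representation, its contragredient. Derived pairings are hardly more flexible. If $\Ext^i_G(\pi\otimes\pi',\mathbb{C})\neq 0$ for some $i$, then $\pi$ and $\pi'$ have dual cuspidal supports. For $\GL_n$ this says that representations with different semisimple Langlands parameters are orthogonal in the derived category.

Over $E=\bar{\F}_p$ the contragredient must be replaced by Kohlhaase's higher smooth duals $S^i$ \cite{Koh17}. These are the cohomology of a duality functor on the derived category of smooth representations, cf.\ \cite{Sor19} and \cite{SS23}. For $\GL_2(\Q_p)$ and $p\geq 5$ the classical picture survives. Kohlhaase showed that on supersingular representations $S^1$ corresponds to the dual Galois representation, up to a twist. Pa\v{s}k\={u}nas showed that the blocks of locally admissible representations are governed by semisimple Galois representations, and that all smooth $\Ext$-groups between different blocks vanish \cite[Sect.~5]{Pas13}. This orthogonality underlies the description of the $p$-adic correspondence for $\GL_2(\Q_p)$ by deformation rings.

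For other groups, Sorensen proved that the higher duals of compact inductions vanish above $\dim(G/B)$, as they do for $\GL_2(\Q_p)$ \cite{Sor19}. For $\GL_2(F)$ the Hecke eigenspaces in mod $p$ cohomology are now known in great generality to have the expected dimension and finite length, see \cite{DLLM26} and its references. It is natural to hope that these global representations, at least, are separated by their Galois parameters. We show that they are not, and that among the general linear groups $\GL_2(\Q_p)$ is the only exception.

Let $F/\Q_p$ be a finite extension and assume $p\nmid 2n$. To an irreducible $\bar\rho:\Gal_F\to\GL_n(E)$, the construction of \cite{CEG+16} attaches nonzero admissible representations
$$
\pi(\bar\rho)\subset\Omega(\bar\rho)
$$
of $\GL_n(F)$. Here $\Omega(\bar\rho)$ is the localized mod $p$ completed cohomology of a definite unitary group, and $\pi(\bar\rho)$ is the Hecke eigenspace in it. They depend on global choices, which may be made arbitrarily and independently for each $\bar\rho$. Put $\bar\rho^*=\bar\rho^\vee\otimes\bar\varepsilon^{1-n}$, where $\varepsilon$ is the cyclotomic character. This is the parameter which should correspond to the dual of $\pi(\bar\rho)$. We write $\St$ for the mod $p$ Steinberg representation and $d$ for the dimension of $G$ over $\Q_p$.

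\begin{thm}\label{main}
Let $G=\GL_n(F)$ with $n\geq 2$, $p\nmid 2n$ and $G\neq\GL_2(\Q_p)$. Let $\bar\rho_1,\bar\rho_2:\Gal_F\to\GL_n(E)$ be any two irreducible representations with the same determinant. Then:
\begin{itemize}
\item[(1)] $\St$ is a subrepresentation of $\pi(\bar\rho_1)\otimes\pi(\bar\rho_2^*)$.
\item[(2)] $\Ext_G^n\big(\pi(\bar\rho_1),\Omega_2\big)\neq 0$, where $\Omega_2=S^d\big(\Omega(\bar\rho_2^*)\big)$. This $\Omega_2$ is a direct summand of completed cohomology localized at a Hecke eigensystem with local Galois representation $\bar\rho_2$.
\item[(3)] Suppose $G$ has no element of order $p$. Then there are irreducible subquotients $\pi_1$ of $\pi(\bar\rho_1)$ and $\pi_2$ of $\pi(\bar\rho_2^*)$ with $\Ext_G^{n+d}(\pi_1\otimes\pi_2,E)\neq0$. Hence $\Ext_G^{n+d-j}\big(\pi_1,S^j(\pi_2)\big)\neq 0$ for some $j$.
\end{itemize}
\end{thm}

All $\Ext$-groups are taken in the category of smooth representations. Part (2) shows that the derived category of complexes with admissible cohomology has no decomposition by Galois parameters which is compatible with completed cohomology. For $\GL_2(\Q_p)$ the theorem is false, cf.\ Remark \ref{sharp}.

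Our second result shows that the phenomenon is local, and is not tied to $\GL_n$ or to irreducible parameters. An admissible $\pi$ has \emph{maximal dimension} if $S^d(\pi)\neq 0$, that is, if $\pi^\vee$ is not a torsion Iwasawa module.

\begin{thm}\label{local}
Let $\mathbf{G}$ be a split, almost simple, simply connected group of rank $r$ over $F$, and let $G$ be the quotient of $\mathbf{G}(F)$ by its center. Assume that the residue degree of $F$ satisfies $f>20\log(2r+2)$. Then for any two admissible representations $\pi,\pi'$ of $G$ of maximal dimension,
$$
\dim_E\Hom_G(\St,\pi\otimes\pi')=\infty.
$$
\end{thm}

There is no condition on $p$ or on the ramification of $F$. To apply the theorem, let $\Gamma\subset G$ be a torsion-free cocompact lattice. Let $\T$ be a commutative ring of $G$-endomorphisms of $C^\infty(\Gamma\backslash G,\Z)$ which acts semisimply over $\mathbb{C}$. The main example is the ring of spherical Hecke operators away from $p$ for a congruence subgroup $\Gamma$. Put $\Omega=C^\infty(\Gamma\backslash G,E)$. For an eigensystem $\m:\T\to E$ occurring in $\Omega$, let $\Omega[\m]\subset\Omega_\m$ be the eigenspace and the generalized eigenspace.

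\begin{cor}\label{hecke}
Let $G$ be as in Theorem \ref{local}. For any two eigensystems $\m,\m'$ occurring in $\Omega$ we have
$$
\St\subset\Omega[\m]\otimes\Omega[\m']\qquad\text{and}\qquad \dim_E\Ext^r_G\big(\Omega[\m],\Omega_{\m'}\big)=\infty .
$$
In particular no $\Omega[\m]$ has a resolution by finite sums of representations $\ind_J^G1$ with $J$ compact open.
\end{cor}

The last assertion bears on a question raised in the introduction of \cite{Sor19}, namely in which generality such resolutions exist. No Galois representations enter the corollary, so it covers the exceptional groups as well.

We expect Theorem \ref{local} to hold whenever $\mathbf{G}(F)\neq\SL_2(\Q_p)$, but we have not proved this. We also stress that our classes lie in the top degree. In semisimple rank at least two they give no information on $\Ext^1$, and so none on the blocks of the abelian category. See Section \ref{questions}.

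We now outline the proofs. The first step is a form of Serre duality. If $\Omega$ is admissible and injective over compact open subgroups, and $r$ is the dimension of the extended building, then
$$
\Ext^r_G(V,\Omega)\simeq\Hom_G\big(\St,V\otimes S^d(\Omega)\big)^\vee .
$$
The space $\Hom_G(\St,V\otimes W)$ is left exact and covariant in both $V$ and $W$. To show that it is nonzero it is therefore enough to understand \emph{subspaces} of $V$ and $W$, and these are accessible even when the representations themselves are not.

For Theorem \ref{main} the subspaces are locally algebraic vectors. In characteristic zero the Steinberg representation is contained in $\tau\otimes\tau^\vee$ for every irreducible principal series $\tau$. This survives reduction modulo $p$ for arbitrary invariant norms on the two factors, which need not be related to each other. So it suffices to find automorphic crystalline lifts of $\bar\rho_1$ and $\bar\rho_2$ with the same Hodge--Tate weights and the same Frobenius eigenvalues. We induce a character from the unramified extension of degree $n$ and interchange two of its weights. This reaches every pair $(\bar\rho_1,\bar\rho_2)$ as soon as there is a third weight to adjust, that is, when $n[F:\Q_p]\geq 3$.

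For Theorem \ref{local} the subspaces are invariants under deep congruence subgroups. A map out of $\St$ is an Iwahori-fixed vector which is killed by $r+1$ corestriction maps, and we count unknowns and equations. The number of equations is governed by the span of the functions on $\mathfrak{sl}_2(\F_q)$ which are constant along some nilpotent line. With complex coefficients this span contains about half of all functions. With coefficients in $E$ the proportion is exponentially small in $f$.

Several of the ingredients are known. The Steinberg representation appears as a dualizing object in the work of Borel and Serre \cite{BS76}, and our duality is a mod $p$ relative of that of Schneider and Stuhler \cite{SS97}, cf.\ \cite{NP20}. The fact that locally algebraic vectors forget the Hodge filtration is the starting point of \cite{BS07}. The degree count in Section \ref{poly} is the one used in \cite{CLP17} and \cite{EG17}. The closest earlier results we know concern $\GL_2(F)$ with $F\neq\Q_p$. They are the extra parameters found by Breuil and Pa\v{s}k\={u}nas \cite{BP12}, and Schraen's theorem that supersingular representations are not finitely presented when $F$ is quadratic \cite{Sch15}.

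\section{Notation}\label{not}

The field $F$ has ring of integers $\OO_F$, uniformizer $\varpi$ and residue field $\F_q$, where $q=p^f$. Representations are smooth and have coefficients in $E=\bar{\F}_p$ unless we say otherwise. For an $E$-vector space, $(\cdot)^\vee$ is the full linear dual. The group $G$ is of one of two kinds:
\begin{itemize}
\item[(I)] $G=\GL_n(F)$, and we put $r=n$;
\item[(II)] $G$ is $\mathbf{G}(F)$ modulo its center, where $\mathbf{G}$ is split, almost simple and simply connected of rank $r$.
\end{itemize}
Let $B=TN$ and $\bar B$ be opposite Borel subgroups. For a ring $A$ we set
$$
\St_A=C^\infty(\bar B\backslash G,A)\Big/\sum_{P\supsetneq\bar B}C^\infty(P\backslash G,A).
$$
The functions supported on the open cell $\bar BB$ map isomorphically onto $\St_A$, so $\St_A|_B\simeq C_c^\infty(N,A)$. In particular $\St_A$ is a cyclic $A[G]$-module. The representation $\St=\St_E$ is irreducible \cite{GK14}.

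For compact open subgroups $J'\subset J$ and a representation $V$, we have the corestriction
$$
\cores_{J'}^J:V^{J'}\to V^J,\qquad v\mapsto\sum_{g\in J/J'}gv .
$$
The higher smooth duals are $S^i(V)=\varinjlim_J\Ext^i_J(V,E)$. The adjoint action of $G$ has determinant one, so a compact open $J$ without $p$-torsion satisfies Poincar\'e duality in dimension $d$ with trivial orientation character (Lazard). That is,
\begin{equation}\label{PD}
\Ext_J^d(V,E)\simeq(V^J)^\vee,\qquad \Ext^i_J(V,E)=0\ \text{ for } i>d,
\end{equation}
and restriction is the transpose of corestriction. Consequently
\begin{equation}\label{top}
S^d(V)=\varinjlim_J\,(V^J)^\vee,
\end{equation}
where the transition maps are the transposes of the corestrictions, cf.\ \cite[Sect.~3]{Koh17}.

We call $\Omega$ \emph{locally injective} if its restriction to every compact open subgroup is an injective smooth representation. A nonzero admissible locally injective representation has maximal dimension.

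\section{The Steinberg representation and the top Ext}\label{duality}

Let $X$ be the extended Bruhat--Tits building of $G$. It is a contractible, locally finite simplicial complex of dimension $r$. (In case (I) the vertices are the lattices in $F^n$, and the maximal simplices are the chains $L_0\supsetneq\cdots\supsetneq L_n=\varpi L_0$.) There are finitely many $G$-orbits of simplices, and the stabilizer $G_\sigma$ of a simplex is compact open and fixes $\sigma$ pointwise. Let $\Sigma_i$ be a set of representatives for the $i$-simplices. Both the chains $C_i(X)$ and the compactly supported cochains $C_c^i(X)$ are isomorphic to $\bigoplus_{\sigma\in\Sigma_i}\ind_{G_\sigma}^G1$.

By \cite[Thm.~5.6]{BS76} we have $H^r_c(X,E)\simeq\St$. So $\St$ is the cokernel of $C_c^{r-1}(X)\to C_c^r(X)$, and for any representation $U$,
\begin{equation}\label{harm}
\Hom_G(\St,U)=\ker\Big(\bigoplus_{\sigma\in\Sigma_r}U^{G_\sigma}\longrightarrow\bigoplus_{\sigma\in\Sigma_{r-1}}U^{G_\sigma}\Big).
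\end{equation}
The map is the signed sum of the corestrictions from a simplex to its faces, each translated back to its representative.

\begin{lem}\label{compact}
Let $\Omega$ be admissible and locally injective. For every compact open $J$ and every smooth $J$-representation $V$ there is a natural isomorphism
$$
\Hom_J(V,\Omega)\simeq\big((V\otimes S^d(\Omega))^J\big)^\vee ,
$$
under which restriction to an open subgroup of $J$ is the transpose of corestriction. Moreover $S^d(\Omega)^J=(\Omega^J)^\vee$. In particular $S^d(\Omega)$ is admissible, and it has maximal dimension if $\Omega\neq0$.
\end{lem}

\begin{proof}
For $J'\vartriangleleft J$ open, $\Omega^{J'}$ is a finitely generated projective $E[J/J']$-module. Corestriction therefore identifies its coinvariants with $\Omega^J$. By (\ref{top}) this gives $S^d(\Omega)^J=(\Omega^J)^\vee$.

Both sides of the isomorphism turn unions in $V$ into inverse limits, so we may assume $V$ is finite-dimensional. Choose $J'$ acting trivially on $V$. Then $A=V^\vee\otimes\Omega^{J'}$ is projective over $E[J/J']$, with $A^J=\Hom_J(V,\Omega)$ and $A^\vee=(V\otimes S^d(\Omega))^{J'}$. Hence the formula
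$$
\langle\cores_{J'}^Ja,w\rangle_J=w(a),\qquad a\in A,\quad w\in(A^\vee)^J,
$$
defines a perfect pairing between $A^J$ and $(A^\vee)^J$. By (\ref{top}) it does not depend on $J'$. Now let $J'\subset J_1\subset J$ and $w\in(A^\vee)^{J_1}$. We have $\cores_{J'}^Ja=\cores_{J'}^{J_1}\big(\sum_{g\in J_1\backslash J}ga\big)$, and so
$$
\langle\cores_{J'}^Ja,w\rangle_{J_1}=\sum_{g\in J_1\backslash J}w(ga)=\langle\cores_{J'}^Ja,\cores_{J_1}^Jw\rangle_J.\qedhere
$$
\end{proof}

\begin{prop}\label{serre}
Let $V$ and $W$ be smooth representations of $G$.
\begin{itemize}
\item[(a)] If $\Omega$ is admissible and locally injective, then $\Ext^i_G(V,\Omega)=0$ for $i>r$, and
$$
\Ext_G^r(V,\Omega)\simeq\Hom_G\big(\St,V\otimes S^d(\Omega)\big)^\vee .
$$
\item[(b)] If $G$ has no element of order $p$, then
$$
\Ext^{r+d}_G(V\otimes W,E)\simeq\Hom_G(\St,V\otimes W)^\vee .
$$
If this group is nonzero, then $\Ext_G^{r+d-j}(V,S^j(W))\neq0$ for some $j$.
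\end{itemize}
\end{prop}

\begin{proof}
For any $U$ the complex $C_\bullet(X)\otimes U$ is a resolution of $U$. Frobenius reciprocity gives a spectral sequence
$$
E_1^{i,j}=\bigoplus_{\sigma\in\Sigma_i}\Ext^j_{G_\sigma}(U,U')\Longrightarrow\Ext_G^{i+j}(U,U'),
$$
in which $d_1$ is the signed sum of the restriction maps.

In (a) take $(U,U')=(V,\Omega)$. Only the row $j=0$ is nonzero, so $\Ext^r_G(V,\Omega)$ is the cokernel of $E_1^{r-1,0}\to E_1^{r,0}$. By Lemma \ref{compact} this map is the transpose of the map in (\ref{harm}) for $V\otimes S^d(\Omega)$.

In (b) take $(U,U')=(V\otimes W,E)$. By (\ref{PD}) the top row is $j=d$, and the same argument applies to it. For the last assertion, the $S^j(W)$ are the cohomology of the internal Hom complex $R\underline{\Hom}(W,E)$, and $R\underline{\Hom}(W,\cdot)$ is right adjoint to $(\cdot)\otimes W$, cf.\ \cite{SS23}. So there is a spectral sequence $\Ext^i_G(V,S^j(W))\Rightarrow\Ext_G^{i+j}(V\otimes W,E)$.
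\end{proof}

\begin{lem}\label{irr}
If $\pi,\pi'$ are admissible and $\St\subset\pi\otimes\pi'$, then $\St\subset\pi_1\otimes\pi_2$ for some irreducible subquotients $\pi_1$ of $\pi$ and $\pi_2$ of $\pi'$.
\end{lem}

\begin{proof}
Admissible representations are Artinian, since their duals are Noetherian. As $\St$ is cyclic, there is a smallest subrepresentation $V\subset\pi$ with $\St\subset V\otimes\pi'$, and $V$ is finitely generated. Let $\pi_1$ be an irreducible quotient of $V$. By minimality $\St\to\pi_1\otimes\pi'$ is nonzero, hence injective. Now repeat the argument in the second variable.
\end{proof}

\begin{rem}\label{sharp}
Let $G=\GL_2(\Q_p)$ with $p\geq5$, and let $\pi_1,\pi_2$ be irreducible supersingular. Then $S^j(\pi_2)=0$ for $j\neq1$, and $S^1(\pi_2)$ is irreducible supersingular \cite[Sect.~5]{Koh17}. If $\St\subset\pi_1\otimes\pi_2$, Proposition \ref{serre}(b) gives a nonzero $\Ext$-group between $\pi_1$ and $S^1(\pi_2)$. By \cite[Sect.~5]{Pas13} this forces $\pi_1\simeq S^1(\pi_2)$. So for this group the Steinberg representation does single out the contragredient.
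\end{rem}

\section{Tensor products of unitary completions}

In the next three sections $G=\GL_n(F)$. Let $\mathcal{E}/\Q_p$ be a finite extension containing $\sqrt q$, with integers $\OO$ and uniformizer $\lambda$. We enlarge it whenever necessary. For smooth or algebraic representations over $\mathcal{E}$, the symbol $(\cdot)^\vee$ denotes the usual contragredient. Parabolic induction is unnormalized. For a unitary Banach representation $\Pi$ with unit ball $\Pi^\circ$ we put $\bar\Pi=\Pi^\circ\otimes_\OO E$.

\begin{lem}\label{ps}
Let $\tau=\Ind_B^G\chi$ be an irreducible smooth principal series over $\mathcal{E}$. Then $\Hom_G(\St_{\mathcal{E}},\tau\otimes\tau^\vee)\neq0$.
\end{lem}

\begin{proof}
The representations $\tau^\vee=\Ind_B^G(\chi^{-1}\delta_B)$ and $\Ind_{\bar B}^G\chi^{-1}$ are the normalized inductions of the same character $\chi^{-1}\delta_B^{1/2}$ from $B$ and from $\bar B$. They have the same semisimplification, and so they are isomorphic. The functions in $\Ind_{\bar B}^G\chi^{-1}$ supported on $\bar BB$ form a $B$-subrepresentation isomorphic to $\chi^{-1}\otimes\St_{\mathcal{E}}|_B$. Therefore
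$$
\Hom_G(\St_{\mathcal{E}},\tau\otimes\tau^\vee)=\Hom_G\big(\St_{\mathcal{E}},\Ind_B^G(\chi\otimes\tau^\vee)\big)=\Hom_B(\St_{\mathcal{E}},\chi\otimes\tau^\vee)\neq0.\qedhere
$$
\end{proof}

\begin{prop}\label{reduce}
Let $\tau$ be as in Lemma \ref{ps}, and let $W\neq 0$ be a finite-dimensional $\Q_p$-algebraic representation of $G$. Let $\Pi_1,\Pi_2$ be unitary Banach representations with $\tau\otimes W\subset\Pi_1$ and $\tau^\vee\otimes W^\vee\subset\Pi_2$. Then $\St\subset\bar\Pi_1\otimes\bar\Pi_2$.
\end{prop}

\begin{proof}
Since $W\otimes W^\vee$ contains the trivial representation, Lemma \ref{ps} gives a nonzero $G$-map $\phi$ from $\St_{\mathcal{E}}$ to the algebraic tensor product $\Pi_1\otimes_{\mathcal{E}}\Pi_2$.

The $G$-stable submodule $\Theta=\Pi_1^\circ\otimes_\OO\Pi_2^\circ$ spans this tensor product and contains no $\mathcal{E}$-line. Indeed, for finite-dimensional subspaces $A_i\subset\Pi_i$ the modules $A_i\cap\Pi_i^\circ$ are finitely generated and saturated in $\Pi_i^\circ$. Their tensor product is then saturated in $\Theta$, so it equals $\Theta\cap(A_1\otimes A_2)$.

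Let $v$ generate $\St_\OO$ over $\OO[G]$. After scaling $\phi$ we have $\phi(v)\in\Theta\setminus\lambda\Theta$. Then $\phi$ maps $\St_\OO$ into $\Theta$, and its reduction $\St\to\Theta\otimes_\OO E=\bar\Pi_1\otimes\bar\Pi_2$ is nonzero. It is injective because $\St$ is irreducible.
\end{proof}

\section{Crystalline lifts with the same Frobenius}

A crystalline representation of $\Gal_F$ is \emph{regular} if its Hodge--Tate weights at each embedding $\kappa:F\to\bar{\Q}_p$ are distinct.

\begin{prop}\label{lifts}
Assume $n\geq2$ and $n[F:\Q_p]\geq3$. Let $\bar\rho_1,\bar\rho_2:\Gal_F\to\GL_n(E)$ be irreducible with the same determinant. Then they have regular crystalline lifts $\rho_1,\rho_2$ such that:
\begin{itemize}
\item[(i)] each $\rho_i$ becomes a sum of crystalline characters over the unramified extension $L/F$ of degree $n$;
\item[(ii)] $\rho_1$ and $\rho_2$ have the same Hodge--Tate weights at every $\kappa$;
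\item[(iii)] $\rho_1$ and $\rho_2$ have isomorphic Weil--Deligne representations, and the Frobenius eigenvalues are the $n$-th roots of a single number.
\end{itemize}
\end{prop}

\begin{proof}
We view characters of $\Gal_L$ as characters of $L^\times$ by class field theory. Since $\bar\rho_i$ is irreducible, it is induced from a character $\bar\chi_i:L^\times\to E^\times$. The determinant of the induction is $\bar\chi_i|_{F^\times}$ times a sign character depending only on $L/F$. So $\bar\chi_1$ and $\bar\chi_2$ agree on $F^\times$.

Fix an embedding $\iota_0:L\to\bar{\Q}_p$, and let $\iota_1$ be its composition with the arithmetic Frobenius of $L/F$. Then $\iota_0\neq\iota_1$, and the two agree on $F$. The group of characters $\OO_L^\times\to E^\times$ is cyclic of order $q^n-1$. It is generated by the reduction $\bar\iota$ of any embedding $\iota$, and $\bar\iota_1=\bar\iota_0^{\,q}$. Write $\bar\chi_i|_{\OO_L^\times}=\bar\iota_0^{\,a_i}$. Then $a_1-a_2=(q-1)c$ for some $c\in\Z$.

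As $[L:\Q_p]\geq3$, there is a third embedding $\iota_2$. Put $k_{\iota_1}=c$, and $k_\iota=0$ for $\iota\neq\iota_1,\iota_2$. Choose $k_{\iota_2}$ such that
$$
\prod_\iota\bar\iota^{\,k_\iota}=\bar\iota_0^{\,a_1}.
$$
Then add multiples of $q^n-1$ to the $k_\iota$ to make them all distinct. Let $k'$ be obtained from $k=(k_\iota)$ by interchanging the entries at $\iota_0$ and $\iota_1$. We get
$$
\prod_\iota\bar\iota^{\,k'_\iota}=\bar\iota_0^{\,a_1-(q-1)(k_{\iota_1}-k_{\iota_0})}=\bar\iota_0^{\,a_2}.
$$

Let $u\in\bar{\Z}_p^\times$ lift $\bar\chi_1(\varpi)=\bar\chi_2(\varpi)$. Define characters $\chi_i:L^\times\to\bar{\Z}_p^\times$ by
$$
\chi_1|_{\OO_L^\times}=\prod_\iota\iota^{k_\iota},\qquad\chi_2|_{\OO_L^\times}=\prod_\iota\iota^{k'_\iota},\qquad\chi_1(\varpi)=\chi_2(\varpi)=u .
$$
They lift $\bar\chi_1$ and $\bar\chi_2$. They are crystalline, being unramified twists of products of Lubin--Tate characters. Put $\rho_i=\Ind_{\Gal_L}^{\Gal_F}\chi_i$. As $L/F$ is unramified, $\rho_i$ is a crystalline lift of $\bar\rho_i$ satisfying (i).

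Up to a sign which depends only on conventions, the weights of $\rho_1$ at $\kappa$ are the $k_\iota$ with $\iota|_F=\kappa$. The same holds for $\rho_2$ and $k'$. This gives regularity and (ii).

The Weil--Deligne representation of $\chi_1$ is the unramified character of $L^\times$ which sends $\varpi$ to
$$
\alpha=u\prod_\iota\iota(\varpi)^{-k_\iota}.
$$
Since $\iota_0(\varpi)=\iota_1(\varpi)$, we get the same number for $\chi_2$. The induction of this character to $F$ is the sum of the $n$ unramified characters which send $\varpi$ to an $n$-th root of $\alpha$. This proves (iii).
\end{proof}

For example, when $n=3$ and $F=\Q_p$ the pairs produced are the inductions of $\omega_3^{a+bp+cp^2}$ and $\omega_3^{b+ap+cp^2}$, up to a common unramified twist. Here $\omega_3$ is a fundamental character of level three. When $n=2$ and $F=\Q_p$, the interchange is conjugation by Frobenius and does not change the induced representation.

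\section{Proof of Theorem \ref{main}}\label{global}

We recall what we need from \cite{CEG+16}, whose normalizations we follow. Let $\rho$ be regular crystalline of dimension $n$, and assume that no two of its Frobenius eigenvalues have ratio $q$. Attached to $\rho$ is the locally algebraic representation
$$
\BS(\rho)=\pi_{\mathrm{sm}}(\rho)\otimes\pi_{\mathrm{alg}}(\rho)
$$
of Breuil and Schneider \cite{BS07}. The first factor is an irreducible unramified principal series which depends only on the Weil--Deligne representation. The second is an irreducible algebraic representation which depends only on the Hodge--Tate weights. Replacing $\rho$ by $\rho^*=\rho^\vee\otimes\varepsilon^{1-n}$ replaces both factors by their contragredients.

Let $p\nmid2n$ and let $\bar\rho$ be irreducible. It has a regular potentially diagonalizable lift, for instance an induced one. So the construction of \cite[Sect.~2]{CEG+16} applies. It gives a patched module $M_\infty$ with an action of $G$, over a complete local ring $R_\infty$ which is an algebra over a power series ring $S_\infty$. We let $\pi(\bar\rho)$ and $\Omega(\bar\rho)$ be the Pontryagin duals of $M_\infty/\m_{R_\infty}$ and $M_\infty/\m_{S_\infty}$, with scalars extended to $E$. We use two facts.

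\begin{itemize}
\item[(P1)] $\Omega(\bar\rho)$ is a direct summand of the space of mod $p$ automorphic forms on a definite unitary group, of infinite level at a place where the group is $G$. The Hecke algebra acts on it through its localization at an eigensystem whose Galois representation at that place is $\bar\rho$. It is admissible and injective over $\GL_n(\OO_F)$. See \cite[Prop.~2.10, Cor.~2.11]{CEG+16}.

\item[(P2)] Let $\rho$ be a lift of $\bar\rho$ as above which is potentially diagonalizable. Then there is a unitary Banach representation $V(\rho)$ containing $\BS(\rho)$ whose reduction is contained in $\pi(\bar\rho)$.
\end{itemize}

In (P2), the unit ball of $V(\rho)$ is the continuous $\OO$-dual of $M_\infty\otimes_{R_\infty,y}\OO$ for a point $y$ above $\rho$. Its reduction is dual to a quotient of $M_\infty/\m_{R_\infty}$, so it lies in $\pi(\bar\rho)$. By \cite[Thm.~4.35]{CEG+16} the locally algebraic vectors of $V(\rho)$ are $\BS(\rho)$ whenever $\rho$ lies on an automorphic component. Potentially diagonalizable lifts do lie on automorphic components, cf.\ the proof of \cite[Cor.~5.4]{CEG+16}.

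\begin{proof}[Proof of Theorem \ref{main}]
The hypothesis $G\neq\GL_2(\Q_p)$ says that $n[F:\Q_p]\geq3$. Choose $\rho_1,\rho_2$ as in Proposition \ref{lifts}. By (i), $\rho_1$ and $\rho_2^*$ are potentially diagonalizable. By (iii) the ratios of their Frobenius eigenvalues are roots of unity, so (P2) applies to both. Write $\BS(\rho_1)=\tau\otimes W$. By (ii) and (iii) we have $\BS(\rho_2)=\tau\otimes W$ as well, and hence $\BS(\rho_2^*)=\tau^\vee\otimes W^\vee$. Proposition \ref{reduce} gives
$$
\St\subset\overline{V(\rho_1)}\otimes\overline{V(\rho_2^*)}\subset\pi(\bar\rho_1)\otimes\pi(\bar\rho_2^*).
$$
This is (1). Part (3) follows from Lemma \ref{irr} and Proposition \ref{serre}(b).

For (2), put $\Omega=\Omega(\bar\rho_2^*)$. It is locally injective by (P1), since every compact subgroup of $G$ is conjugate into $\GL_n(\OO_F)$. By Lemma \ref{compact} we have $\Omega_2^J=(\Omega^J)^\vee$ for all $J$, with inclusions and corestrictions transposed to each other. It follows that $\Omega_2$ is admissible and locally injective, and that $S^d(\Omega_2)=\Omega$. Proposition \ref{serre}(a) now gives
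$$
\Ext^n_G\big(\pi(\bar\rho_1),\Omega_2\big)\simeq\Hom_G\big(\St,\pi(\bar\rho_1)\otimes\Omega(\bar\rho_2^*)\big)^\vee,
$$
which is nonzero by (1).

It remains to identify $\Omega_2$. The automorphic forms of level $J$ are the sections of a local system on a finite set, and the tame level in \cite{CEG+16} is small enough for the arithmetic stabilizers to be trivial. Summation over this set pairs them perfectly with the forms for the dual local system. Under this pairing corestriction is transposed to inclusion, and the Hecke operator of $g$ is transposed to that of $g^{-1}$. So by (\ref{top}), $\Omega_2$ is a direct summand of the space of forms for the dual local system. Its eigensystem is dual to that of $\Omega$, and so has local Galois representation $(\bar\rho_2^*)^*=\bar\rho_2$.
\end{proof}

\begin{rem}
Emerton, Gee and Hellmann \cite{EGH} conjecture a functor from smooth representations to complexes of sheaves on a stack of Galois representations, compatible with patching. If it exists, part (2) shows that it does not take $\pi(\bar\rho_1)$ to a complex supported at $\bar\rho_1$. The support must contain every irreducible representation with the same determinant.
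\end{rem}

\section{Functions constant along lines}\label{poly}

We turn to Theorem \ref{local}. The following lemma is the point at which the characteristic of $E$ matters. Put
$$
\eta=2e^{-f/20}.
$$

\begin{lem}\label{lines}
Let $\ell_0,\ldots,\ell_q$ be $\F_q$-lines through the origin in $\F_q^3$. Let $\mathcal{F}_i$ be the space of functions $\F_q^3\to E$ which are invariant under translation by $\ell_i$. Then
$$
\dim_E(\mathcal{F}_0+\cdots+\mathcal{F}_q)\leq\eta\,(q+1)q^2 .
$$
\end{lem}

\begin{proof}
The functions $\F_p^N\to E$ have a basis consisting of the monomials $x_1^{e_1}\cdots x_N^{e_N}$ with $0\leq e_j\leq p-1$. Those of degree at most $D$ span all functions given by polynomials of degree at most $D$, since the relation $x^p=x$ lowers degrees. For a random monomial, the numbers $e_j/(p-1)$ are independent, lie in $[0,1]$ and have mean $\frac12$. By Hoeffding's inequality \cite{Hoe63}, their sum is at least $\frac N2+t$ with probability at most $e^{-2t^2/N}$. The same bound holds for the probability that it is at most $\frac N2-t$.

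Take $D=\frac{49}{40}f(p-1)$. Let $\mathcal{P}$ be the space of functions of degree at most $D$ on $\F_q^3\simeq\F_p^{3f}$. With $N=3f$ and $t=\frac{11}{40}f$ we get
$$
\dim\mathcal{P}\leq q^3e^{-121f/2400}\leq q^3e^{-f/20}.
$$
On the other hand $\mathcal{F}_i$ is the space of functions on $\F_q^3/\ell_i\simeq\F_p^{2f}$, and the monomials of degree at most $D$ on this quotient pull back into $\mathcal{P}$. We count the remaining monomials with $N=2f$ and $t=\frac{9}{40}f$:
$$
\dim\mathcal{F}_i/(\mathcal{F}_i\cap\mathcal{P})\leq q^2e^{-81f/1600}\leq q^2e^{-f/20}.
$$
So the sum has dimension at most $\big(q^3+(q+1)q^2\big)e^{-f/20}\leq\eta(q+1)q^2$.
\end{proof}

\section{Counting invariants}\label{count}

From now on $G$ is of kind (II). Fix a chamber of $X$ with stabilizer $I$, and let $P_0,\ldots,P_r$ be the stabilizers of its panels. Then $[P_s:I]=q+1$. The closed chamber is a fundamental domain, so (\ref{harm}) reads
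\begin{equation}\label{iwahori}
\Hom_G(\St,U)=\{w\in U^I:\ \cores_I^{P_s}w=0\text{ for }s=0,\ldots,r\}.
\end{equation}

Choose a point $x$ inside the chamber and a point $x_s$ inside the $s$-th panel. For a large integer $m$ consider the Moy--Prasad subgroups \cite{MP94}
$$
J_m=\mathbf{G}(F)_{x,m+},\qquad K_{s,m}=\mathbf{G}(F)_{x_s,m+}.
$$
They meet the center trivially, and we view them in $G$. We have $J_m\vartriangleleft I$ and $K_{s,m}\vartriangleleft P_s$.

Let $a_s$ be the simple affine root vanishing at $x_s$. The only affine roots with value $m$ at $x_s$ are $m\pm a_s$. So $J_m$ contains $K_{s,m}$ with index $q$, and is generated by it and the root group of $m+a_s$. The quotient $\mathbf{G}(F)_{x_s,m}/K_{s,m}$ is $P_s$-equivariantly isomorphic to the Lie algebra of the reductive quotient at $x_s$. It contains the copy $\mathfrak{s}\simeq\F_q^3$ of $\mathfrak{sl}_2(\F_q)$ attached to $a_s$. (The coroot is nonzero modulo $p$ because $\mathbf{G}$ is simply connected.) The subgroup $J_m/K_{s,m}$ is a root line in $\mathfrak{s}$, and its $P_s$-conjugates are $q+1$ lines in $\mathfrak{s}$.

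Put $v_m=[I:J_m]$. If $\tau$ is an admissible representation of $I$ whose dual is torsion, then
\begin{equation}\label{small}
\dim\tau^{J_m}\leq\dim\tau^{K_{s,m}}=o(v_m)\qquad(m\to\infty).
\end{equation}
Indeed, for a uniform open subgroup $H$ one has $\dim\tau^{H^{p^j}}=O(p^{j(d-1)})$, cf.\ \cite[Prop.~2.18]{EP20}. Each $K_{s,m}$ contains some $H^{p^j}$ with index bounded independently of $m$.

For a compact open $P\subset G$ and an admissible $\pi$, set
$$
\rk_P(\pi)=[P:H]^{-1}\,\mathrm{rank}_{E[\![H]\!]}(\pi^\vee),
$$
where $H\vartriangleleft P$ is open and uniform. This does not depend on $H$, and it is positive exactly when $\pi$ has maximal dimension. We have $\rk_I(\pi)=(q+1)\rk_{P_s}(\pi)$. Let $C^\infty(P)$ be the regular representation of $P$ over $E$.

\begin{lem}\label{generic}
There are integers $a\geq 0$ and $b\geq1$ with $a/b=\rk_P(\pi)$, and $P$-equivariant maps
$$
\pi^{\oplus b}\longrightarrow C^\infty(P)^{\oplus a},\qquad C^\infty(P)^{\oplus a}\longrightarrow\pi^{\oplus b},
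$$
whose kernels have torsion duals.
\end{lem}

\begin{proof}
A finite normal subgroup of $P$ is centralized by an open subgroup. It therefore acts trivially on the Lie algebra, and so it is trivial. By \cite[Thm.~A]{AB07} the Noetherian ring $\Lambda=E[\![P]\!]$ is then prime. Its classical ring of quotients $Q$ is simple Artinian, and it is obtained by inverting the nonzero elements of $E[\![H]\!]$ on either side. Thus $Q\otimes_\Lambda(\pi^\vee)^b\simeq Q^a$ for suitable $a$ and $b$, and comparing ranks gives $a/b=\rk_P(\pi)$. Clearing denominators on the left, and on the right, we obtain maps $\Lambda^a\to(\pi^\vee)^b$ and $(\pi^\vee)^b\to\Lambda^a$ with torsion cokernels. Their duals are the required maps.
\end{proof}

Taking $J_m$-invariants in the lemma and using (\ref{small}), we find
\begin{equation}\label{growth}
\dim\pi^{J_m}=\rk_I(\pi)\,v_m+o(v_m).
\end{equation}

\begin{lem}\label{tensor}
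Let $(P,K_m)$ be $(I,J_m)$ or $(P_s,K_{s,m})$. Let $\pi,\pi'$ be admissible, and let $W_m\subset\pi^{K_m}$ be $P$-stable subspaces. Then
$$
\dim(W_m\otimes\pi')^P=\rk_P(\pi')\dim W_m+o(v_m).
$$
\end{lem}

\begin{proof}
For $\pi'=C^\infty(P)$ the formula holds with no error term. Apply the left exact functor $(W_m\otimes\cdot)^P$ to the two maps of Lemma \ref{generic} for $\pi'$. This gives the upper and the lower bound, provided that $\dim(W_m\otimes\tau)^P=o(v_m)$ whenever $\tau$ has torsion dual. To see this, embed $\pi$ in $C^\infty(P)^{\oplus c}$. Then $W_m$ embeds in $E[P/K_m]^{\oplus c}$, and so $(W_m\otimes\tau)^P$ embeds in $(\tau^{K_m})^{\oplus c}$. We conclude by (\ref{small}).
\end{proof}

The span of the $P_s$-translates of $\pi^{J_m}$ is a sum of $q+1$ subspaces of dimension $\dim\pi^{J_m}$. The next lemma says that this sum is far from direct when $f$ is large.

\begin{lem}\label{span}
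Let $\pi$ be admissible, and let $W_{s,m}\subset\pi^{K_{s,m}}$ be the span of the $P_s$-translates of $\pi^{J_m}$. Then
$$
\dim W_{s,m}\leq\eta\,(q+1)\rk_I(\pi)\,v_m+o(v_m).
$$
\end{lem}

\begin{proof}
Consider first $C^\infty(P_s)$ in place of $\pi$. The span in question is the sum of the spaces of functions on $P_s/K_{s,m}$ which are invariant under one of the $q+1$ conjugates of $J_m/K_{s,m}$. The group $\mathfrak{s}$ acts freely on $P_s/K_{s,m}$, with $(q+1)v_m/q^2$ orbits. We apply Lemma \ref{lines} on each orbit, and find that the span has dimension at most $\eta(q+1)^2v_m$.

In general, the first map of Lemma \ref{generic} for $P=P_s$ sends $W_{s,m}^{\oplus b}$ into $a$ copies of this span. By (\ref{small}) its kernel on $W_{s,m}^{\oplus b}$ has dimension $o(v_m)$. The lemma follows, since $(q+1)a/b=\rk_I(\pi)$.
\end{proof}

\section{Proof of Theorem \ref{local} and its corollary}

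We prove a quantitative statement. By (\ref{iwahori}) we may view $\Hom_G(\St,\pi\otimes\pi')$ as a subspace of $\pi\otimes\pi'$. Let $\mathcal{H}_m(\pi,\pi')$ be its intersection with $\pi^{J_m}\otimes\pi'$.

\begin{prop}\label{quant}
For any admissible representations $\pi,\pi'$ of $G$,
$$
\dim\mathcal{H}_m(\pi,\pi')\geq\big(1-(r+1)\eta\big)\rk_I(\pi)\rk_I(\pi')\,v_m-o(v_m).
$$
\end{prop}

\begin{proof}
The space $\mathcal{H}_m(\pi,\pi')$ is the kernel of the corestriction map
$$
(\pi^{J_m}\otimes\pi')^I\longrightarrow\bigoplus_{s=0}^r(W_{s,m}\otimes\pi')^{P_s}.
$$
By Lemma \ref{tensor} and (\ref{growth}), the source has dimension $\rk_I(\pi)\rk_I(\pi')v_m+o(v_m)$. By Lemmas \ref{tensor} and \ref{span}, each summand of the target has dimension at most
$$
\rk_{P_s}(\pi')\cdot\eta(q+1)\rk_I(\pi)\,v_m+o(v_m)=\eta\,\rk_I(\pi)\rk_I(\pi')\,v_m+o(v_m).\qedhere
$$
\end{proof}

The hypothesis $f>20\log(2r+2)$ says exactly that $(r+1)\eta<1$. Since $v_m\to\infty$, Theorem \ref{local} follows.

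\begin{proof}[Proof of Corollary \ref{hecke}]
Compact open subgroups of $G$ act freely on $\Gamma\backslash G$ with finitely many orbits. So $\Omega$ is admissible and locally injective, and so are its direct summands $\Omega_\m$ and $\Omega_{\m'}$. In particular they have maximal dimension.

The ring $\T\otimes\T$ acts locally finitely on $\Omega_\m\otimes\Omega_{\m'}$. It preserves the subspace $\Hom_G(\St,\Omega_\m\otimes\Omega_{\m'})$, which is nonzero by Theorem \ref{local}. This subspace therefore contains an eigenvector, and an eigenvector is a map $\St\to\Omega[\m]\otimes\Omega[\m']$. This proves the first assertion.

Now put $\pi'=S^d(\Omega_{\m'})$, which is admissible of maximal dimension. By Proposition \ref{serre}(a) we have to show that
$$
c=\dim\Hom_G(\St,\Omega[\m]\otimes\pi')
$$
is infinite. Suppose it is finite. Let $A_m$ be the image of $\T\otimes E$ in $\End(\Omega_\m^{J_m})$, a finite-dimensional local $E$-algebra. Then $\mathcal{H}_m(\Omega_\m,\pi')$ is an $A_m$-module whose socle has dimension at most $c$. It embeds in $c$ copies of the injective hull $A_m^\vee$ of the residue field, so
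$$
\dim\mathcal{H}_m(\Omega_\m,\pi')\leq c\dim A_m .
$$

We claim that $\dim A_m=o(v_m)$, which contradicts Proposition \ref{quant}. The dimension of $A_m$ is at most the rank of the image of $\T$ in $\End C(\Gamma\backslash G/J_m,\Z)$. By semisimplicity this rank is the number of complex eigensystems of level $J_m$. The eigenspaces are $I$-stable, so their number is at most the length of $C(\Gamma\backslash G/J_m,\mathbb{C})\simeq\mathbb{C}[I/J_m]^{\oplus h}$ as an $I$-representation. Here $h=|\Gamma\backslash G/I|$. By Cauchy--Schwarz this length is at most $h\sqrt{k_mv_m}$, where $k_m$ is the number of conjugacy classes of $I/J_m$. Finally $k_m/v_m$ is the proportion of commuting pairs in $I/J_m$. It tends to the measure of the set of commuting pairs in $I\times I$, which is zero. This proves the claim.

If $\Omega[\m]$ had a resolution by finite sums of representations $\ind_J^G1$, then $\Ext^\bullet_G(\Omega[\m],\Omega_{\m'})$ would be computed by a complex whose terms are finite sums of spaces $\Omega_{\m'}^J$. These are finite-dimensional, so no such resolution exists.
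\end{proof}

\section{Some open questions}\label{questions}

Theorem \ref{main} allows every $F$ but needs irreducible parameters. Theorem \ref{local} allows all eigensystems but needs a large residue degree. The two proofs are unrelated, and we expect a common generalization.

\begin{quest}
Does Theorem \ref{local} hold whenever $\mathbf{G}(F)\neq\SL_2(\Q_p)$?
\end{quest}

The count in Proposition \ref{quant} treats the $r+1$ equations as independent, although they satisfy relations coming from the faces of codimension two. These relations will presumably be needed for $F=\Q_p$.

When $G$ has semisimple rank at least two, our results leave room for an orthogonality statement in low degrees.

\begin{quest}
Let $G=\GL_n(\Q_p)$ with $n\geq3$, and fix a central character. If $\bar\rho_1\not\simeq\bar\rho_2$ are irreducible, do the groups $\Ext^i$ between $\pi(\bar\rho_1)$ and $\pi(\bar\rho_2)$ vanish for $i<n-1$?
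\end{quest}

A positive answer would suggest that Galois parameters still separate the blocks of the abelian category of admissible representations of $\GL_n(\Q_p)$, even though they do not decompose the derived category.

\end{document}
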